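# Gradient descent is worst-case optimal in low dimension: deterministic lower bounds for finding stationary points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient descent finds an $\varepsilon$-stationary point of a smooth nonconvex function with $O(\varepsilon^{-2})$ queries. The known proofs that no method does better use a dimension that grows as $\varepsilon\to0$. We prove that every deterministic method needs $\Omega(\varepsilon^{-2})$ queries of values and gradients already in dimension five.

If only the upper curvature is bounded, which is all that the classical analysis uses, we determine the complexity in every dimension $d\ge3$. It is of order $\min\{L\Delta/\varepsilon^2,(LD/\varepsilon)^{2(d-1)/(d+1)}\}$, up to logarithms when $d=3$. Here $L$ is the curvature bound, $\Delta$ the initial gap and $D$ the radius of the initial sublevel set. Since faster methods exist in the plane, three is the critical dimension for this class.

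## 1 Introduction

Rotaru, Glineur and Patrinos [13] determined the exact worst case of gradient descent for every constant stepsize in $(0,2/L)$ and all curvature bounds. Their worst-case functions have at most three variables, whatever the number of iterations. Each is built against one particular method. We ask whether so few variables suffice against all deterministic methods, including those that search the whole space.

A few queries can wall in a valley of a low-dimensional function. Our resisting oracle prevents this by repeatedly lowering the terrain between past queries, at all scales.

### 1.1 Notations and Definitions

**Definition 1.1.** For $L>0$ and $\mu\in[-\infty,0)$, the class $\mathcal F_{\mu,L}$ consists of the differentiable $f:\mathbb R^d\to\mathbb R$ for which $\frac L2\|\cdot\|^2-f$ and $f-\frac\mu2\|\cdot\|^2$ are convex. For $\mu=-\infty$ the second condition is dropped.

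Thus $\mathcal F_{-L,L}$ is the class of functions with $L$-Lipschitz gradient. A *deterministic method* starts at $x_0=0$. It chooses each further query as an arbitrary function of the problem parameters and of the values and gradients seen so far. Its output counts as a query. We write $B(c,r)$ for a closed ball.

**Definition 1.2.** The complexity $Q_\mu$ is the least $N$ such that some deterministic method achieves $\min_{i<N}\|\nabla f(x_i)\|\le\varepsilon$ for every $f\in\mathcal F_{\mu,L}$ with
$$f(0)-\inf f\le\Delta,\qquad \{f\le f(0)\}\subseteq B(0,D).$$
We allow $D=\infty$.

Gradient descent with stepsize $1/L$ gives $Q_\mu\le2L\Delta/\varepsilon^2+1$.

### 1.2 Prior work

Cartis, Gould and Toint [4] showed that the exponent $2$ is sharp for steepest descent, and [13] gives the exact constants. Carmon, Duchi, Hinder and Sidford [3] proved the bound $\Omega(\varepsilon^{-2})$ for all methods, in a dimension polynomial in $1/\varepsilon$.

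The fixed-dimension problem goes back to Vavasis [14]. He proved a deterministic lower bound $\Omega(\varepsilon^{-1/2})$ on the square and an upper bound $O(\varepsilon^{-2d/(d+2)})$ on the cube. The cut-and-flow method of Bubeck and Mikulincer [2] lowers the latter exponent to $2(d-1)/(d+1)$. Chewi, Bubeck and Salim [5] treat $d=1$. Hollender and Zampetakis [7] settle $d=2$, where the unconstrained complexity is $\Theta(1/\varepsilon)$. These works leave open whether gradient descent is optimal in some fixed dimension.

We use several earlier ideas. Resisting oracles come from [12], and adversaries that avoid enclosure appear in discrete local search [11]. Hierarchical escape strategies solve the angel problem in three dimensions [1, 9]. Paths are embedded as valleys in [2, 8, 14]. Lemma 4.2 is a maximal-function argument in the spirit of [6], and our smoothing is that of Lasry and Lions [10].

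### 1.3 Paper organization and main contributions

1. Under an upper curvature bound alone, we determine the complexity for $d\ge4$, and up to logarithms for $d=3$ (Theorem 2.1).
2. For Lipschitz gradients, gradient descent is optimal among deterministic methods for every $d\ge5$ (Theorem 2.2).
3. For Lipschitz gradients, the bounds of item 1 apply to every method that avoids strict saddles (Theorem 2.3).

Section 2 states the results, and Section 3 reduces the lower bounds to a game. Section 4 gives two winning strategies, and Section 5 proves the matching upper bounds.

## 2 Performance bounds

The table shows the dependence on $\varepsilon$ for $D=\infty$. A tilde hides logarithms.

| Class | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|
| $\mathcal F_{-\infty,L}$ | $\tilde\Theta(\varepsilon^{-2})$ | $\Theta(\varepsilon^{-2})$ | $\Theta(\varepsilon^{-2})$ |
| $\mathcal F_{-L,L}$ | open | open | $\Theta(\varepsilon^{-2})$ |
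| $\mathcal F_{-L,L}$, strict saddles rejected | $\tilde\Omega(\varepsilon^{-2})$ | $\Omega(\varepsilon^{-2})$ | $\Omega(\varepsilon^{-2})$ |

### 2.1 Performance bounds under an upper curvature bound

**Theorem 2.1.** *Let $d\ge3$ and*
$$T:=\min\Big\{\frac{L\Delta}{\varepsilon^2},\ \Big(\frac{LD}{\varepsilon}\Big)^{\frac{2(d-1)}{d+1}}\Big\}\ge2.$$
*There are constants $c_d,C_d>0$ such that*
$$c_dT\le Q_{-\infty}\le C_dT\quad(d\ge4),\qquad \frac{c_3T}{\log^2T}\le Q_{-\infty}\le C_3T\quad(d=3).$$

For $d=2$ the complexity is $O((L\Delta/\varepsilon^2)^{2/3})$ by Corollary 5.2, so the dimension cannot be lowered.

### 2.2 Performance bounds for weakly convex functions

**Theorem 2.2.** *There is an absolute constant $c>0$ such that, for $d\ge5$, $D=\infty$ and every $\mu<0$,*
$$Q_\mu\ge c\,\min\{L,-\mu\}\,\Delta/\varepsilon^2 .$$

**Theorem 2.3.** *The lower bounds of Theorem 2.1 also hold on $\mathcal F_{-L,L}$ for the following task: query a point $x$ with $\|\nabla f(x)\|\le\varepsilon$ at which no unit direction has second derivative $-L$.*

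## 3 Preliminary results for the proofs

A *center* is a pair $(c,v)\in\mathbb R^d\times\mathbb R$, with position $c$ and value $v$. The adversary maintains a closed set $\mathcal C$ of centers that contains $(0,0)$. One center, the *sink*, has the smallest value, and $\sigma$ denotes its position. The *envelope* is
$$\phi(y):=\min_{(c,v)\in\mathcal C}\ v+\tfrac12\|y-c\|^2 .$$
A minimizing center is *active* at $y$, with *gradient* $y-c$. Let $G(y)$ be the compact set of these gradients. The function $\phi-\frac12\|\cdot\|^2$ is concave. By Danskin's theorem, its superdifferential at $y$ is $\operatorname{conv}G(y)-y$.

**The game.** Each round has three steps.

1. A point $x$ is announced.
2. The adversary adds *admissible* centers, meaning that $v+\frac12\|y-c\|^2\ge\phi(y)$ for every earlier pin $y$.
3. An arbitrary point $y$ with $\|y-x\|\le\frac12\|y-\sigma\|$ becomes a *pin*.

The envelope can only decrease, and its value at a pin never changes. Step 3 implies
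$$\|y-\sigma\|\ge\tfrac23\|x-\sigma\|.\tag{1}$$
A round is *won weakly* if every element of $G(y)$ has norm at least $1$. It is *won strongly* if every element of $\operatorname{conv}G(y)$ has norm at least $\frac12$.

**Lemma 3.1.** *Fix a deterministic method and a strategy for $N$ rounds. In each case below, there are a play with final envelope $\phi$ and a function $f\ge\phi-1$ with $f(0)\le0$, such that the stated property holds at the first $N$ queries.*

*(i) If the strategy wins strongly: $f\in\mathcal F_{-2,2}$ and $\|\nabla f\|\ge\frac12$.*

*(ii) If it wins weakly: $f\in\mathcal F_{-2,2}$, and either $\|\nabla f\|\ge1$ or some unit direction has second derivative $-2$.*

*(iii) If it wins weakly: $f\in\mathcal F_{-\infty,2}\cap C^\infty$ and $\|\nabla f\|\ge1$.*

*Proof.* For (i) and (ii), let $f(x):=\max_y\phi(y)-\|x-y\|^2$. Then $f\ge\phi$, and $f(0)\le0$ because $\phi\le\frac12\|\cdot\|^2$. The function $f+\|\cdot\|^2$ is a supremum of affine functions, so it is convex. The function
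$$f(x)-\|x\|^2=\max_y\ \big(\phi(y)-\tfrac12\|y\|^2\big)-\tfrac12\|y-2x\|^2$$
is concave. Hence $f\in\mathcal F_{-2,2}$. The maximizer $y$ is unique and is characterized by $2(y-x)\in\operatorname{conv}G(y)$. Moreover, $\nabla f(x)=2(y-x)$.

Announce each query $x$. After step 2, answer with the current $f$ and pin the maximizer $y$. This is legal: the sink has the smallest value, so every element of $G(y)$ has norm at most $\|y-\sigma\|$. Later envelopes are smaller and agree at $y$. Thus $y$ remains the maximizer and the answer remains valid. This proves (i).

In (ii), suppose $\|\nabla f(x)\|<1$. Then $\nabla f(x)\notin G(y)$, so it is not an extreme point of $\operatorname{conv}G(y)$. Hence $y$ is the maximizer for all points of a segment centered at $x$, now and later. On that segment $f=\phi(y)-\|\cdot-y\|^2$.

For (iii), we may assume that the queries $x_i$ are distinct. Pin $y=x_i$ and answer with $\phi(x_i)$ and any $g_i\in G(x_i)$. At the end,
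$$q_i(x):=\phi(x_i)+\langle g_i,x-x_i\rangle+\|x-x_i\|^2\ge\phi(x)+\tfrac12\|x-x_i\|^2 .$$
So near $x_i$, the function $q_i$ is strictly smaller than all the others. Put $f(x):=\mathbb E\min_i(q_i(x)+\xi_i)$, where the $\xi_i$ are independent with a smooth even density supported in $[-\delta,\delta]$. Then $f$ is $C^\infty$ and $f-\|\cdot\|^2$ is concave. For small $\delta$, we have $f\ge\phi-1$ and $f=q_i$ near $x_i$. ∎

The next lemma explains why lowering the terrain helps.

**Lemma 3.2 (Shielding).** *Suppose that every point of $B(c,s)$ is within $s/2$ of a center of value at most $u$. Let $v>u-\frac38s^2$. Then $v+\frac12\|y-c\|^2>\phi(y)$ whenever $\|y-c\|\ge s$.*

*Proof.* Use the point of $B(c,s)$ nearest to $y$. It gives
$$\phi(y)\le u+\tfrac12\big(\|y-c\|-\tfrac s2\big)^2\le u-\tfrac38s^2+\tfrac12\|y-c\|^2.\qquad∎$$

## 4 Proofs of performance bounds

**Proofs organization.** Sections 4.1 and 4.2 give a weakly winning strategy for $d\ge3$. Sections 4.3 to 4.5 are independent of them and give a strongly winning strategy for $d=5$. Section 4.6 deduces the theorems. Probability is used only to show that suitable moves exist.

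### 4.1 Paths that avoid balls

The *weight* of a finite family $\mathcal B$ of balls $B(c_i,\rho_i)$ is $|\mathcal B|:=\sum_i\rho_i^{d-1}$. By *most* of a ball we mean a measurable subset with at least $3/4$ of its volume.

**Lemma 4.1.** *Let $B_1,B_2$ be balls of radius at least $t$, with $\|p-q\|\le\ell$ on $B_1\times B_2$. Suppose $4^d\ell t^{-d}|\mathcal B|\le\frac18$, and let $E$ be most of $B_1$. Then most of $B_2$ is joined to $E$ by segments that avoid $\mathcal B$.*

*Proof.* Take independent uniform points $p\in B_1$ and $q\in B_2$. For each $\theta\in[0,1]$, the point $(1-\theta)p+\theta q$ lies in $B(c,2\rho)$ with probability at most $(4\rho/t)^d$. If $[p,q]$ meets $B(c,\rho)$ and $\rho\le\ell$, this happens for a set of $\theta$ of measure at least $\rho/\ell$.

So $[p,q]$ meets $B(c,\rho)$ with probability at most $4^d\ell t^{-d}\rho^{d-1}$. This bound is trivial when $\rho>\ell$. Summing over $\mathcal B$, the unjoined fraction $\beta$ of $B_2$ satisfies $\frac34\beta\le\frac18$. ∎

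Put $\kappa:=16^{-d}/8$. A point $p$ is *clear* for $\mathcal B$ if
$$\sum_{\|c_i-p\|\le t}\rho_i^{d-1}\le\kappa t^{d-1}\qquad\text{for all }t\ge0 .$$
In that case $\rho_i\le\frac12\|c_i-p\|$ for all $i$. In particular, $p$ lies outside the balls.

**Lemma 4.2.** *Let all radii in $\mathcal B$ be at least $s$, and let $r>0$.*

*(i) The points that are not clear are covered by a family with radii at least $s$ and weight at most $5^{d-1}|\mathcal B|/\kappa$.*

*(ii) A clear point $p$ is joined to most of $B(p,r)$ by polygonal paths in $B(p,r)$ that avoid $\mathcal B$ and have length at most $3r$.*

*(iii) Clear points $a,p$ with $\|a-p\|\le3r$ are joined by a polygonal path in $B(a,7dr)$ that avoids $\mathcal B$ and has length at most $36dr$.*

*Proof.* (i) A point $p$ that is not clear violates the inequality for some $t\ge s$, and these radii are bounded. Vitali's covering lemma selects disjoint balls $B(p,t)$ whose fivefold dilates cover all such points. They are finitely many, since each contains some $c_i$. Summing the violated inequalities bounds their weight.

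(ii) Start from a radius $t=2^{-k}r$ so small that $B(p,t)$ meets no ball. The balls that meet $B(p,2t)$ have centers within $4t$ of $p$, so their weight is at most $\kappa(4t)^{d-1}$. Lemma 4.1 with $\ell=3t$ therefore passes from most of $B(p,t)$ to most of $B(p,2t)$. Repeat until the radius is $r$.

(iii) Apply (ii) at both points with radius $6dr$. The two balls share a fraction at least $(1-\frac1{4d})^d\ge\frac34$ of their volume, so the two reachable sets intersect. ∎

### 4.2 A weakly winning strategy in dimension at least three

**Proposition 4.3.** *Let $d\ge3$ and $N\ge2$. Put $\Lambda=\log N$ if $d=3$, and $\Lambda=1$ otherwise. The adversary can win $N$ rounds weakly using centers with*
$$v\ge-C_d\Lambda^2N,\qquad\|c\|\le C_d\Lambda N^{\frac{d+1}{2(d-1)}}.$$

The strategy adds centers only along polygonal paths, with values changing at unit rate in arc length. A *move* starts at the sink and descends to a new sink. A *drain* descends to the current sink.

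Every center $(c,v)$ other than the sink then has a unit vector $u$ with $(c+tu,v-t)\in\mathcal C$ for small $t>0$. If this center is active at $y$, then $\langle y-c,u\rangle\le-1$. So a round is won weakly as soon as $\|y-\sigma\|\ge1$.

**Parameters.** Let $A:=1+10^{d-1}/\kappa$. Fix an integer $M$ with
$$b:=M^{\frac{d+1}{2(d-1)}}\ge4(8d)^dA .$$
Then fix $\eta>0$ sufficiently small in terms of $d$ and $M$. Let $J$ be minimal with $M^J\ge N$. Put
$$s_j=s_0M^{j/2},\quad r_j=\eta^{-\frac1{d-1}}s_0b^j,\quad H_{-1}=3r_{-1},\quad H_j=MH_{j-1}+6Mr_j .$$
Thus $M^js_j^{d-1}=\eta r_j^{d-1}$. Since $b=M$ for $d=3$ and $b<M$ for $d\ge4$, we have $H_j=O(s_0\Lambda M^j)$ for $j\le J$. Taking $s_0$ to be a large constant times $\Lambda$ ensures
$$H_j+36dr_j<\tfrac38s_j^2\qquad(0\le j\le J).\tag{2}$$

**Lemma 4.4 (Episode of level $j$).** *Let the sink be $(a,v)$. Let $\mathcal B$ have radii at least $s_j$ and weight at most $\eta r_j^{d-1}$. Assume that $a$ is clear, and that $(c,v-H_j)$ is admissible for every $c\in B(a,7dr_j)$ outside the balls of $\mathcal B$.*

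*Then the adversary can win $M^j$ rounds weakly. Afterwards it can move the sink to any point in most of $B(a,r_j)$, arriving with value at least $v-H_j$. All centers used lie in $B(a,7dr_j)$.*

*Proof.* Write $r=r_j$, $s=s_j$ and $r'=r_{j-1}$.

*Lowering the terrain.* Choose a finite $s/2$-net of the clear points of $B(a,3r)$. Join each net point to $a$ by a drain, using Lemma 4.2(iii). The drains have values in $[v,v+36dr]$, so they are admissible.

Let $\mathcal B'$ consist of the balls of Lemma 4.2(i) with doubled radii, together with $B(y,s)$ for each pin $y$ made so far in this episode. At all times $|\mathcal B'|\le A\eta r^{d-1}$. For small $\eta$, both $s$ and all radii in $\mathcal B'$ are smaller than $r'$. We claim that
$$(c,v-H_j)\text{ is admissible for every }c\in B(a,2r)\text{ outside }\mathcal B'.\tag{3}$$
Indeed, $B(c,s)$ consists of points of $B(a,3r)$ that are clear for $\mathcal B$. The hypothesis handles the older pins. Lemma 3.2 and (2) handle the new ones.

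*Playing the rounds.* We play $M$ sub-episodes if $j\ge1$, and a single round if $j=0$. We maintain that, before and after each of them, the sink can reach most of $B(a,r)$. Initially this follows from Lemma 4.2(ii).

Let $q$ be uniform in $B(a,r)$, and let $\mathcal B_q$ consist of the balls of $\mathcal B'$ that meet $B(q,7dr')$. Then
$$\mathbb E|\mathcal B_q|\le(8d/b)^dA\eta r^{d-1}\le\tfrac14\eta r'^{\,d-1}.$$
We exclude three events.

- $|\mathcal B_q|>\eta r'^{\,d-1}$. This has probability at most $\frac14$.
- The point $q$ is not clear for $\mathcal B'$. By Lemma 4.2(i), this has probability at most $\frac18$ for small $\eta$.
- If $j=0$: the point $q$ is within $3r'$ of the announced point. This has probability at most $\frac18$.

Some reachable $q$ avoids all three, and we move the sink there.

If $j\ge1$, we play an episode of level $j-1$ with the family $\mathcal B_q$. Its admissibility hypothesis follows from (3).

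If $j=0$, we end the round. By (1), the pin $y$ is at distance at least $2r'\ge1$ from $q$. So the round is won, and $B(y,s)$ misses $B(q,r')$. By Lemma 4.2(ii), paths of length at most $H_{-1}$ reach most of $B(q,r')$.

In both cases the sink can now reach most of $B(q,r')$. Since $3(4b)^dA\eta\le\frac18$ for small $\eta$, Lemma 4.1 applies with $\ell=3r$ and $t=r'$. One further segment therefore reaches most of $B(a,r)$.

The total length of all moves is at most $3r+M(H_{j-1}+3r)\le H_j$. This justifies every use of (3). ∎

Proposition 4.3 is the case $j=J$, $(a,v)=(0,0)$, $\mathcal B=\emptyset$.

### 4.3 A strategy in dimension five

The preceding strategy leaves saddles between the pins. To remove them, we lower only star-shaped regions and let the sink travel in nearly one direction.

**Proposition 4.5.** *There is $c>0$ such that, for $d=5$ and all large $H$, the adversary can win $cH$ rounds strongly using centers with $v\ge-H$.*

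Write $x=(\bar x,x_z)\in\mathbb R^4\times\mathbb R$. We call $\bar x$ the *projection* and $x_z$ the *height*, and we let $e$ be the vertical unit vector. For a large $h_0$, define the scales by $h_{j-1}=h_j^{0.85}$ and
$$k_j=\frac{h_j}{\log h_j},\quad s_j=3\sqrt{h_j},\quad W_j=\frac{k_{j-1}}{300},\quad\alpha_j=\frac{4W_j}{k_j},\quad R_j=\alpha_jh_j .$$
We choose $J$ and $h_0$ with $h_J=H$ and $h_0$ in a fixed range $[h_*,h_*^{1/0.85}]$, where $h_*$ is a large constant.

At level $j$ we write $h=h_j$. The symbols $\lesssim$ and $\approx$ hide constants and powers of $\log h$. Thus
$$W_j,R_j\approx h^{0.85},\quad W_{j-1},R_{j-1}\approx h^{0.7225},\quad\alpha_j\approx h^{-0.15},\quad s_{j+1}\le h^{0.59}.$$

**The trail.** The sink traces a polygonal graph over the height, with slope at most $\tau=1/100$. A trail point $c$ has value $-c_z$. Initially the trail is the vertical half-line ending at the origin.

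**Chambers.** A chamber of level $j$ has a tip $a$ on the trail, a cone $K$ and a cylinder $Z$:
$$K=\{a+t(\xi,1):\|\xi\|\le\alpha_j,\ 0\le t\le h_j\},$$
$$Z=\{c:\|\bar c-\bar a\|\le2R_j,\ -k_j\le c_z-a_z\le h_j+2k_j\}.$$
Its *floor* $S$ consists of the points $c\in K$ such that the segment $[a,c]$ keeps distance at least $2s_{j+1}$ from every pin present at its creation. Creating the chamber adds the centers
$$\big(c,\ -a_z+(c_z-a_z)+10\big),\qquad c\in S .$$
Their values lie between $-c_z+10$ and $-c_z+2h_j+10$. The part of $K$ removed by one pin is that pin's *shadow*.

At creation we will ensure that the pins $y\in Z$ satisfy
$$\|\bar y-\bar a\|\ge h^{0.74},\qquad\sum_y\|\bar y-\bar a\|^{-3}\le h^{-2.13}.\tag{4}$$
In particular, there are $\lesssim h^{0.42}$ such pins, and hence $\lesssim h^{0.42}$ shadows.

A ray of $K$ can meet $B(y,2s_{j+1})$ only at height $\gtrsim h^{0.89}$ above the tip. So the directions $\xi$ of one shadow form a set of diameter $\lesssim h^{-0.3}$. Each shadow therefore has the following properties.

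- **(S1)** Its distance from the axis is at least $\frac12\|\bar y-\bar a\|$.
- **(S2)** Its projection lies within distance $\lesssim h^{0.7}$ of a segment of length $R_j$.
- **(S3)** Its part in any height interval of length $2h_{j-1}$ has a projection of diameter $\lesssim h^{0.7}$.

**Visiting a chamber.** The sink passes vertically through the tip and continues to height $a_z+k_j$, and the chamber is created. The sink then makes $m_j+1$ *hops*, where
$$m_0=1,\qquad m_j=\lfloor(1-12\delta_j)h_j/h_{j-1}\rfloor,\qquad\delta_j=1/\log h_{j-1}.$$
A hop is a segment that rises by $k_{j-1}$ and ends above a *landing point* $w\in B(\bar a,W_j)\subset\mathbb R^4$. Each hop is followed by one of three actions.

- After the last hop, the sink *exits*: it rises vertically to height $a_z+h_j+k_j$.
- After the first hop at level $0$, the current round ends.
- After any other hop, the heights above the sink are cut into consecutive closed *slots* of length $h_{j-1}+3k_{j-1}$. The sink rises vertically to the first slot that contains at most $h_{j-1}\log h_{j-1}$ pins of $Z$. There it visits a *child*: a chamber of level $j-1$ with axis through $w$, whose cylinder spans the slot.

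The game is the visit of one *top* chamber, of level $J$ and with tip $0$. It stops at the last round, so the sink never exits the top chamber.

A visit at level $j$ lasts $N_j=m_0\cdots m_j$ rounds. Since $\sum_j\delta_j$ is small,
$$h_j/(2h_0)\le N_j\le h_j .$$
So $Z$ holds at most $2h$ pins during the visit, and the skipped slots have total length at most $5\delta_jh$. For $j\ge1$, the last hop ends at most
$$k_j+m_j(h_{j-1}+3k_{j-1})+5\delta_jh+k_{j-1}\le h-k_j$$
above the tip. The bound $h-k_j$ is immediate for $j=0$.

Hops stay within $2W_j$ of the axis, so their slope is at most $3W_j/k_{j-1}=\tau$. At those heights the cone has radius at least $4W_j$. Thus $K$ contains the $2s_j$-neighborhood of each hop and the cylinder of each child.

### 4.4 Choice of the landing points

To the height range of a hop we associate balls $B(c_i,\rho_i)\subset\mathbb R^4$ as follows.

- Each pin $y\in Z$ contributes $B(\bar y,2s_j)$.
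- Consider the part of a shadow within $2s_j$ of that height range. If it is nonempty, it contributes a ball of radius $\lesssim h^{0.7}$. The ball is centered in the projection of that part and contains the projection's $2s_j$-neighborhood. This is possible by (S3).

Put $\Psi(u):=\sum_i(\rho_i/\|u-c_i\|)^3$. We use two elementary facts in $\mathbb R^4$.

- **(P1)** The segment from $u\in B(\bar a,2W_j)$ to a uniform point of $B(\bar a,W_j)$ meets one of the balls with probability $O(\Psi(u))$. This follows by adding solid angles.
- **(P2)** The mean of $\|u-c\|^{-3}$ over $u\in B(w,t)$ is $O(\max\{t,\|w-c\|\}^{-3})$.

We impose five conditions on each hop and its landing point $w$.

- **(M1)** The hop has distance greater than $2s_j$ from all pins and from the chamber's shadows.
- **(M2)** The vertical line through $w$ has distance greater than $3s_{j+1}$ from these shadows and from the pins in $Z$.
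- **(M3)** If the chamber has a further hop, then $\Psi(w)\le h^{-0.02}$. Here $\Psi$ is formed for that hop's heights, using the current pins.
- **(M4)** If a child follows, its cylinder meets no shadow of the present chamber, and (4) holds for the child.
- **(M5)** If the round ends, then $\|w-\bar x\|\ge W_0/10$ for the announced point $x$.

**Lemma 4.6.** *If these conditions held in all earlier rounds, they can be met in the current one.*

*Proof.* Draw each landing point of the round independently and uniformly from its ball. A round has at most two hops per level. The slot and the heights of the next hop do not depend on $w$. For each condition, we bound the probability that it is the first to fail.

Condition (M5) fails with probability at most $10^{-4}$.

By (S2), condition (M2) fails with probability
$$\lesssim h\cdot h^{4(0.59-0.85)}+h^{0.42}h^{3(0.7-0.85)}\lesssim h^{-0.03}.$$

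By (P2),
$$\mathbb E\Psi(w)\lesssim(h\cdot h^{1.5}+h^{0.42}h^{2.1})\,h^{-2.55}\lesssim h^{-0.03}.$$
So (M3) fails with probability $\lesssim h^{-0.01}$.

For (M4), property (S3) shows that the child's cylinder meets a shadow with probability $\lesssim h^{0.42+4(0.7225-0.85)}=h^{-0.09}$. Now write $h'=h_{j-1}$, so that $W_j\approx h'$. The slot holds $\lesssim h'$ pins of $Z$. The first part of (4) therefore fails with probability $\lesssim h'^{\,1+4(0.74-1)}=h'^{-0.04}$. The sum in (4) has mean $\lesssim h'R_{j-1}/W_j^4\approx h'^{-2.15}$, so the second part fails with probability $\lesssim h'^{-0.02}$.

For (M1) there are three cases.

*The first hop of a visit.* It starts on the axis, and no pin has appeared since the chamber was created. By (4) and (S1), $\Psi(\bar a)\lesssim h^{2.1-2.13}$. By (P1), the failure probability is $\lesssim h^{-0.03}$.

*A later hop with $j\ge1$.* It starts above the last landing point $u$ of the preceding child. This point is drawn in the current round, uniformly in $B(w^-,W_{j-1})$, where $w^-$ is the chamber's previous landing point. By (P1), (P2) and (M3) for $w^-$, the shadows and the older pins cause failure with probability $O(h^{-0.02})$.

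At most $h_{j-1}$ pins are newer. At each height, the projection of the hop has density $O(W_{j-1}^{-4})$. The newer pins therefore cause failure with probability
$$\lesssim h_{j-1}(s_j/W_{j-1})^4\approx h^{0.85+2-2.89}=h^{-0.04}.$$

*The second hop at level $0$.* The older obstacles are handled by (P1) and (M3). By (1) and (M5), the single new pin is at distance at least $W_0/15$ from the start. The hop can approach it only after rising by $W_0/20$. From there on its projection has density $O(W_0^{-4})$, which gives probability $O((s_0/W_0)^4)$.

The total failure probability is at most $10^{-4}+O(\sum_{j\ge0}h_j^{-0.005})$. This is less than $1$ for large $h_*$. ∎

**Admissibility.** Call a new center at $c$ *safe* in a chamber of level $j$ if $B(c,2s_j)\subseteq S$ and no pin lies within $s_j$ of $c$. Its value is at least $-c_z\ge-a_z-h_j$, while the floor has values at most $-a_z+h_j+10$. Since $\frac38s_j^2>2h_j+10$, Lemma 3.2 gives:
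$$\text{a safe center is admissible, and it is active only within distance }s_j.\tag{5}$$

The following centers are safe in a given chamber.

- Its hops, by (M1).
- The vertical stretch from a hop to the first hop of the following child, by (M2).
- The floor and the exit of each child. Their $2s_j$-neighborhoods lie in the child's cylinder, which lies in $S$ by (M4). Nearby pins are excluded by the definition of the child's floor and by the child's condition (M2).

The only remaining centers are the top floor and the initial vertical stretch. They are added before any pin exists. Hence the strategy is legal.

### 4.5 Absence of critical points

*Proof of Proposition 4.5.* The strategy plays at least $H/(2h_0)$ rounds, and all values are at least $-H$. Let $y$ be the pin of a round. It suffices to find $V\ne0$ with $\langle g,V\rangle\ge\frac12\|V\|$ for all $g\in G(y)$. By (1), (M5) and (5), the sink is not active at $y$.

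**Floor gradients.** Call a chamber *flat* if $y-e\in S$. The only floor center of a flat chamber that can be active is $y-e$, whose gradient is $e$. By (5), a chamber is flat whenever a center that is safe in it is active. Its ancestors are then flat too, because floors are nested.

Sibling chambers of level $j$ have cones separated in height by more than $2s_{j+1}$. By (5), the chambers with an active floor center therefore form a chain. Only the innermost one can fail to be flat. If it does, we call it *exceptional*. Let $j$ be its level and $a$ its tip, and put $s=s_{j+1}$.

Let $c$ be an active floor center of the exceptional chamber, with gradient $g$. Unless the chamber is the top one, $\|g\|<s$. We have $c\ne a$, since the trail has a smaller value at $a$. Moving $c$ toward $a$ gives
$$\langle g,c-a\rangle\ge c_z-a_z .\tag{6}$$

Suppose that the chamber is the top one, or that $\|\bar y-\bar a\|\le20s$. By (S1) and (4), no shadow is near $c$. So $\bar c$ is the point nearest to $\bar y$ in its horizontal section of $K$. Hence $\bar g=\|\bar g\|\nu$, where $\nu$ is the horizontal unit vector along $\bar y-\bar a$ (arbitrary if $\bar y=\bar a$). Then (6) yields
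$$\langle g,e+\nu\rangle\ge g_z+\alpha_j\|\bar g\|\ge1 .\tag{7}$$

**Case 1: no trail center is active.** If there is no exceptional chamber, take $V=e$. If (7) applies, take $V=e+\nu$.

Otherwise $\|g\|\le\|y-a\|/20$ for every exceptional gradient. Since the cone is narrow, $c_z-a_z\ge0.9\|y-a\|$. Take $V=y-a$. Then (6) gives $\langle g,V\rangle\ge0.9\|V\|$, and also $\langle e,V\rangle\ge0.85\|V\|$.

**Case 2: a trail center $c^*$ is active,** with gradient $g^*$. Moving along the trail in both directions shows that every active trail gradient satisfies
$$|g_z+1|\le\tau\|\bar g\| .$$
Since the trail has slope at most $\tau$, we get $\|\bar g-\bar g^*\|\le\tau^2(\|\bar g\|+\|\bar g^*\|)$. Hence $\|\bar g-\bar g^*\|\le10^{-3}\|\bar g^*\|$. Moreover,
$$\phi(y)=-y_z+g_z^*+\tfrac12\|g^*\|^2.\tag{8}$$

Suppose $\|\bar g^*\|\le2$. Then $\phi(y)\le-y_z+2$, whereas every floor center gives at least $-y_z+9.5$. So only trail centers are active, and $V=-e$ works.

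Suppose now $\|\bar g^*\|>2$, and take $V=e+\bar g^*/\|\bar g^*\|$. Every active trail gradient satisfies $\langle g,V\rangle\ge-1+0.98\|\bar g^*\|\ge0.9$, and $\langle e,V\rangle=1$. It remains to treat an exceptional chamber.

If this chamber is not the top one, then $y$ lies in its parent's floor, so $\phi(y)\le-y_z+2h_{j+1}+10$. By (8), $\|g^*\|<s$. Thus $c^*$ is within $2s<k_j$ of the cone. Whether or not the chamber is the top one, there are three possibilities.

- *$c^*$ lies between the start of the chamber's first hop and the end of its last.* Then $c^*$ is safe in the chamber or in a descendant. The chamber would be flat, so this is impossible.
- *$c^*$ lies on the vertical stretch through the tip.* Then $\bar g^*=\bar y-\bar a$, and (7) gives $\langle g,V\rangle\ge1$.
- *$c^*$ lies on the exit.* Then $c$ is within $2s$ of the exit. It is away from the lateral boundary of $K$ and, by (M2), from all shadows. Hence $\bar g=0$, and (6) gives $\langle g,V\rangle=g_z\ge1$.

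Since $\|V\|=\sqrt2$, the round is won strongly. ∎

### 4.6 Proofs of the lower bounds

Given a function $f$ from Lemma 3.1 and a number $\ell>0$, consider
$$x\mapsto\frac{32\varepsilon^2}{\ell}\,f\Big(\frac{\ell x}{8\varepsilon}\Big).$$
This rescaling turns curvature $\pm2$ into $\pm\ell$, and gradient norm $\frac12$ into $2\varepsilon$.

*Proof of Theorem 2.2.* Combine Proposition 4.5 with Lemma 3.1(i). Take $\ell=\min\{L,-\mu\}$ and $H+1=\ell\Delta/(32\varepsilon^2)$. If $H$ is below the threshold of Proposition 4.5, the claim follows from $Q_\mu\ge1$ after decreasing $c$. For $d>5$, use a function of the first five coordinates. ∎

*Proof of the lower bounds in Theorems 2.1 and 2.3.* Combine Proposition 4.3 with parts (iii) and (ii) of Lemma 3.1, respectively. Before rescaling, $f\ge\phi-1$ and $f(0)\le0$. So the initial gap is $O(\Lambda^2N)$, and the initial sublevel set has radius $O(\Lambda N^{(d+1)/(2d-2)})$.

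Rescale with $\ell=L$. Both constraints of Definition 1.2 hold when $N$ is a small multiple of $T$ for $d\ge4$, or of $T/\log^2T$ for $d=3$. Bounded values of $T$ are again absorbed in the constant. ∎

## 5 Tightness of performance bounds

Gradient descent attains the first term of $T$. For the second, we check that the cut-and-flow method of [2] needs only upper curvature. Adapting its grid to the current box avoids a logarithmic factor.

**Proposition 5.1.** *For $d\ge2$ and $LD\ge\varepsilon$, we have $Q_{-\infty}\le C_d(LD/\varepsilon)^{2(d-1)/(d+1)}$.*

*Proof.* Rescale so that $L=\varepsilon=1$. We maintain a box $P$ and a point $x\in P$ with $f>f(x)$ on $\partial P$. Initially $P=[-2D,2D]^d$ and $x=0$. Along a unit gradient step, $f$ never exceeds its initial value, so the step stays in $P$. Unless $\|\nabla f(x)\|\le1$, the step lowers $f$ by more than $\frac12$.

Let $\ell\ge1$ be the longest side of $P$, and let $\Pi$ be the slice that bisects it. Put $s=\ell^{(d-1)/(d+1)}$. Query an $s$-net of $\Pi$ with $O((\ell/s)^{d-1})=O(s^2)$ points. Replace $x$ by the best point among these and $x$.

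A minimizer of $f$ on $\Pi$ either lies in $\partial P$ or has gradient normal to $\Pi$. In the second case, the nearest net point has a value larger by at most $s^2/2$. In both cases $\min_\Pi f\ge f(x)-s^2/2$.

Take $\lfloor s^2\rfloor+1$ gradient steps. Either one of them finds a point with gradient norm at most $1$, or afterwards $f(x)<\min_\Pi f$. In the latter case, keep the half of $P$ that contains $x$.

The longest side halves every $d$ cuts, so the costs form a geometric series. Once $\ell<1$, the interior minimizer of $f$ on $P$ shows that $f(x)-\min_Pf\le d/2$. At most $d+1$ further steps then suffice. ∎

This completes the proof of Theorem 2.1.

**Corollary 5.2.** *For $d=2$, $D=\infty$ and $L\Delta\ge\varepsilon^2$, we have $Q_{-\infty}=O((L\Delta/\varepsilon^2)^{2/3})$.*

*Proof.* With $L=\varepsilon=1$, apply Proposition 5.1 with tolerance $\frac12$ to $f+\frac12\sqrt{1+\|\cdot\|^2}$. This function has upper curvature $\frac32$, and its initial sublevel set has radius at most $2\Delta+1$. Its gradient differs from $\nabla f$ by at most $\frac12$. ∎

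## 6 Conclusion

The rate of gradient descent on nonconvex functions does not depend on high dimension for its optimality. Five variables force every deterministic method down to the same rate. Under the upper curvature bound alone, four variables suffice, three suffice up to logarithms, and two do not.

We have not determined the complexity on $\mathcal F_{-L,L}$ in dimensions three and four when strict saddles are accepted. We also do not know whether the logarithms for $d=3$ are necessary. Our adversary adapts to the queries, so the bounds make no claim about randomized methods.

## References

1. B. Bollobás, I. Leader. The angel and the devil in three dimensions. *J. Combin. Theory Ser. A* 113, 2006.
2. S. Bubeck, D. Mikulincer. How to trap a gradient flow. *COLT*, 2020.
3. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I. *Math. Program.* 184, 2020.
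4. C. Cartis, N. Gould, Ph. Toint. On the complexity of steepest descent, Newton's and regularized Newton's methods for nonconvex unconstrained optimization problems. *SIAM J. Optim.* 20, 2010.
5. S. Chewi, S. Bubeck, A. Salim. On the complexity of finding stationary points of smooth functions in one dimension. *ALT*, 2023.
6. J. Heinonen, P. Koskela. Quasiconformal maps in metric spaces with controlled geometry. *Acta Math.* 181, 1998.
7. A. Hollender, M. Zampetakis. The computational complexity of finding stationary points in non-convex optimization. *COLT*, 2023.
8. P. Hubáček, E. Yogev. Hardness of continuous local search: query complexity and cryptographic lower bounds. *SODA*, 2017.
9. M. Kutz. Conway's angel in three dimensions. *Theoret. Comput. Sci.* 349, 2005.
10. J.-M. Lasry, P.-L. Lions. A remark on regularization in Hilbert spaces. *Israel J. Math.* 55, 1986.
11. D. Llewellyn, C. Tovey, M. Trick. Local optimization on graphs. *Discrete Appl. Math.* 23, 1989.
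12. A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.
13. T. Rotaru, F. Glineur, P. Patrinos. Exact worst-case convergence rates of gradient descent: a complete analysis for all constant stepsizes over nonconvex and convex functions. arXiv:2406.17506.
14. S. Vavasis. Black-box complexity of local minimization. *SIAM J. Optim.* 3, 1993.
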